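\documentclass[leqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Spin}{{\rm Spin}}

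\begin{document}

\title{The $p$-curvature conjecture for rigid $G$-local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's $p$-curvature conjecture for rigid $G$-local systems on the punctured projective line, where $G$ is any connected reductive group. We determine the primes at which the $p$-curvature of such a system vanishes in terms of the Galois conjugates of its monodromy.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$. Let $\pi$ be the fundamental group of $\PP^1\setminus\{x_1,\dots,x_r\}$, with its usual generators $\gamma_1,\dots,\gamma_r$ of product one. A $G$-local system $\rho:\pi\to G(\CC)$ is \emph{irreducible} if its image lies in no proper parabolic subgroup. We call it \emph{rigid} if it is irreducible and its local monodromies $g_i=\rho(\gamma_i)$ satisfy
\begin{equation}\label{dimf}
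\sum_{i=1}^r \operatorname{codim} C_G(g_i)=2\dim G^{\rm der}.
\end{equation}
This says that the corresponding differential equation has no accessory parameters as an equation with group $G$. It usually has many when it is viewed in a linear representation of $G$.

Grothendieck's conjecture predicts that a connection has finite monodromy if its $p$-curvature vanishes for almost all primes $p$. Katz proved it for rigid $\GL_n$-local systems \cite[Thm.~9.4.1]{Ka96}, by building them from rank one with the middle convolution. No such algorithm is known for general $G$. Dettweiler and Reiter \cite{DR} found constructions for the orthogonally rigid local systems with monodromy group $G_2$, and asked whether all orthogonally rigid local systems can be obtained in a similar way. We extend Katz's theorem to all $G$ without constructing the local systems.

\begin{thm}\label{thm1}
Let $G$ be a connected reductive group, and let $\nabla$ be an algebraic $G$-connection on the punctured projective line with rigid monodromy. If the $p$-curvature of $\nabla$ vanishes for almost all $p$, then its monodromy group is finite.
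\end{thm}

This covers the symplectically rigid equations, the orthogonally rigid equations of odd rank or trivial determinant, and all rigid equations of exceptional type.

The theorem follows from a statement about individual primes. Fix a split form of $G$ over $\ZZ$ and put $\rho^\sigma=\sigma\circ\rho$ for $\sigma\in\Aut(\CC)$. We call $\rho$ \emph{unitary} if its image is relatively compact. If the $g_i$ have finite order, then $\rho$ corresponds to a connection $D(\rho)$ on an orbifold projective line. Its underlying $G$-bundle is denoted $E(\rho)$.

\begin{thm}\label{thm2}
Let $\rho$ be rigid, with local monodromies of finite order. There is an integer $M$ with the following property. For every $\sigma\in\Aut(\CC)$, and for almost all reductions to a characteristic $p$ such that $\sigma(\zeta)=\zeta^p$ for all $\zeta\in\mu_M$:
\begin{enumerate}
\item[(i)] If $\rho$ is unitary, the Frobenius pullback of $E(\rho)$ is isomorphic to $D(\rho^\sigma)$.
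\item[(ii)] The $p$-curvature of $D(\rho)$ vanishes if and only if $\rho^{\sigma^{-1}}$ is unitary.
\end{enumerate}
If $\rho$ is unitary, its traces in every representation of $G$ lie in $\QQ(\mu_M)$.
\end{thm}

In particular, vanishing of the $p$-curvature is a congruence condition on $p$, as it is for hypergeometric equations \cite{BH}.

Other parts of Katz's theory have already been carried over to $G$. Rigid local systems with quasi-unipotent local monodromies are integral by Klevdal and Patrikis \cite{KP}, and F\ae rgeman \cite{Fae} shows that they are motivic. This does not give Theorem~\ref{thm1}. The conjecture holds for Gauss--Manin connections \cite{Ka72}, but it is open for their direct summands, where Andr\'e's theorem \cite{An} assumes that a motivic Galois group is connected. Esnault and Groechenig \cite{EG20} proved that a rigid connection on a projective variety with vanishing $p$-curvatures is unitary. To get finiteness one needs all Galois conjugates to be unitary, and so one has to match Frobenius with the Galois action on the coefficients. In \cite{EG26} they do this for \emph{privileged} local systems, which are singled out by their local monodromies and the dimension of their deformation space. That is the closest earlier work, and it contains the counterpart of Theorem~\ref{thm2}(i) for privileged systems.

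The difficulty for general $G$ is that local monodromies do not single out a rigid local system. The tables of \cite{DR} contain local data with two or four solutions. The same happens for simply connected groups and local monodromies of finite order. For example, let $\mathcal L_c$ be the rank two system with eigenvalues $a^{\pm1},b^{\pm1},c^{\pm1}$ at $0,1,\infty$. For general roots of unity $a,b,c,c'$, the systems
\[
{\rm MC}_{-1}(\mathcal L_c\otimes\mathcal L_{c'})\quad\text{and}\quad{\rm MC}_{-1}(\mathcal L_{-c}\otimes\mathcal L_{-c'})
\]
are non-isomorphic rigid $\Sp_4$-local systems with the same local monodromies, by the rules in \cite{Ka96,DR00}.

We prove Theorem~\ref{thm2}(i) by induction on $\dim G$. If no local monodromy can be deformed with constant centralizer, a classification shows that a unitary rigid $\rho$ is finite (Section~\ref{iso}). Otherwise we move one local monodromy until the bundle ceases to be stable, which produces a rigid local system for a Levi subgroup (Section~\ref{fam}). The resulting family is periodic in its parameter. In characteristic $p$, a shift of the parameter by $p$ carries the statement from the Levi subgroup back to $\rho$ (Section~\ref{main}). One sign is left open by the induction, and it is determined in the Appendix. The use of periodicity in characteristic $p$ is borrowed from Etingof and Varchenko \cite{EV}, who compute eigenvalues of $p$-curvatures with it. The walls of the stability region are studied in \cite{TW}, and their relation to unitary rigid $\GL_n$-local systems in \cite{Be}.

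We do not treat disconnected groups such as ${\rm O}_{2n}$. It would be interesting to know whether Theorem~\ref{thm2} holds for them.

\section{Preliminaries on orbifold bundles and connections}\label{pre}

\subsection{Orbifold bundles}
Let $X$ be the projective line with an orbifold point of order $N$ at each $x_i$, and let $\Omega$ be its canonical bundle. Objects on $X$ may be viewed as equivariant objects on a finite Galois cover. Near $x_i$ we use a coordinate $z$ such that $z^N$ is a coordinate on $\PP^1$. On the formal disc a $G$-bundle is trivial, with $\mu_N$ acting through a homomorphism to $G$, called its \emph{local type}. The cohomology of a vector bundle is that of its sheaf of invariant sections on $\PP^1$. We freely add points $x_i$ and replace $N$ by a multiple. This changes neither morphisms nor cohomology.

If $g_i^N=1$ for all $i$, then $D(\rho)$ is a connection without poles on $X$, and its local types correspond to the classes of the $g_i$. For a linear local system $W$ we put $H^j(W)=H^j_{\dR}(X,D(W))$. If $W$ and its dual have no invariants, then
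\begin{equation}\label{scott}
0\le \dim H^1(W)=\sum_i\operatorname{rk}(g_i-1)-2\dim W,
\end{equation}
which is Scott's inequality \cite{Sc}. For semisimple $G$ with Lie algebra $\g$, an irreducible $\rho$ has $H^0(\g_\rho)=0$, and it is rigid if and only if $H^1(\g_\rho)=0$. Its orbit is then open among the tuples in the given conjugacy classes. Hence only finitely many rigid local systems have given local monodromies.

For unitary $W$ we have $H^0(W)=H^0(E(W))$ and $H^1(W)=H^{1,0}(W)\oplus H^{0,1}(W)$, with $H^{0,1}(W)\cong H^1(E(W))$. Let $\rho$ be unitary and represent $\beta\in H^{0,1}(\g_\rho)$ by an antiholomorphic form. The connection $d+\beta$ is flat, because $d\beta=0$ and $[\beta,\beta]$ has type $(0,2)$. Let $E_\beta$ be its holomorphic bundle. The Kodaira--Spencer map of this family at $\beta=0$ is bijective, so the $E_\beta$ fill a neighbourhood of $E(\rho)$ in the stack of bundles.

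\subsection{Stability}
We use two known facts over $\CC$.
\begin{enumerate}
\item[(R)] For a connected reductive group $L$, the map $\rho\mapsto E(\rho)$ identifies conjugacy classes of irreducible unitary local systems with Ramanathan-stable $L$-bundles on which all characters have degree zero. This is the equivariant form of Ramanathan's theorem \cite{Ra}; see \cite{TW,BS}.
\item[(H)] For simply connected $G$, the stack of $G$-bundles with given local types is smooth and irreducible. These bundles are torsors under a parahoric group scheme \cite{BS}, so this is a case of Heinloth's theorem \cite{He}.
\end{enumerate}

Let $G$ be semisimple. Positive characteristics are always assumed large in terms of $G$ and the other fixed data. We call a $G$-bundle \emph{stable} if every non-zero subsheaf of its adjoint bundle which is a commutative algebra of nilpotent elements has negative degree. For connections we only test horizontal subsheaves. Stability is open in families, by properness of the Quot scheme.

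Over $\CC$, a connection without poles is stable if and only if its monodromy is irreducible. Indeed, a subgroup normalizing a non-zero commutative algebra of nilpotent elements lies in a proper parabolic subgroup, and a parabolic subgroup normalizes the centre of its nilradical. The same two facts and (R) show that for bundles we recover Ramanathan's notion.

The next lemma is the usual argument for uniqueness of stable limits \cite{La}.

\begin{lem}\label{sep}
Let $\mathcal P,\mathcal P'$ be $G$-bundles, or logarithmic $G$-connections, on $X$ over a complete discrete valuation ring with algebraically closed residue field. Suppose that their geometric generic fibres are isomorphic, that the special fibre of $\ad\mathcal P$ is semistable, and that the special fibre of $\mathcal P'$ is stable. Then their special fibres are isomorphic.
\end{lem}

\begin{proof}
After a finite extension there is an isomorphism $g$ over the fraction field. Let $\epsilon$ be a uniformizer and let $b$ be minimal such that $\epsilon^b\Ad(g)$ is integral. Since $\Ad(g)$ preserves the Killing form, $b\ge0$. If $b=0$, then $\Ad(g)$ extends to an isomorphism, and so does $g$, because $\Ad$ is a finite morphism. If $b>0$, the reduction of $\epsilon^b\Ad(g)$ is a non-zero map whose image is a commutative algebra of nilpotent elements. The image is horizontal in the case of connections, and has degree $\ge0$ by semistability. This contradicts stability.
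\end{proof}

\begin{lem}\label{uniq}
Let $G$ be simply connected and let $\rho$ be unitary and rigid, with local monodromies of finite order. Every unitary $\rho'$ with the same local conjugacy classes is conjugate to $\rho$.
\end{lem}

\begin{proof}
Since $H^1(\ad E(\rho))=0$, the bundle $E(\rho)$ is an open point of the stack in (H). It therefore specializes to $E(\rho')$, whose adjoint bundle is semistable. By Lemma~\ref{sep}, $E(\rho')\cong E(\rho)$. Thus $\rho'$ is irreducible, and (R) applies.
\end{proof}

\subsection{Reduction modulo $p$}
Finitely many algebraic objects over $\CC$ can be defined over a finitely generated ring $R\subset\CC$. A statement holds \emph{for almost all $s$} if, after enlarging $R$, it holds for all homomorphisms $s:R\to k=\overline{\FF}_p$ and all $p$. We write a subscript $s$ for reduction. For almost all $s$, reduction preserves the dimensions of cohomology groups, stability and semistability, and it keeps non-isomorphic objects non-isomorphic.

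Given $\sigma$ and $M$, we call $s$ \emph{admissible} if $\sigma(\zeta)=\zeta^p$ for all $\zeta\in\mu_M$. This asks that $p$ lie in a given residue class prime to $M$, so admissible $s$ exist however large $R$ is.

Let $F$ be the absolute Frobenius of $X_s$. Every pullback $F^*E$ carries a canonical connection. By Cartier's theorem, these are exactly the connections with zero $p$-curvature, and horizontal subsheaves of $F^*E$ correspond to subsheaves of $E$. For a vector bundle $E$ we have $H^0_{\dR}(F^*E)\cong H^0(E)$ and a Frobenius-semilinear exact sequence
\begin{equation}\label{conj}
0\to H^1(E)\xrightarrow{F^*} H^1_{\dR}(F^*E)\to H^0(E\otimes\Omega)\to0.
\end{equation}

\subsection{Flags and modifications}
Let $G$ be simply connected. Let $\tau:\mu_N\to G$ and $\xi:\GG_m\to G$ take values in the standard maximal torus. Write $\g=\bigoplus\g_n$ for the grading by $\xi$, and let $P$ be the parabolic subgroup with Lie algebra $\g_{\ge0}$. We also write $\xi$ for its derivative in $\g$.

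Let $E$ have local type $\tau$ at $x_1$. A \emph{framing} of $E$ is a trivialization on the formal disc at $x_1$ in which $\mu_N$ acts by $\tau$. Two framings define the same \emph{flag} if their values at $z=0$ differ by an element of $P^\tau$. The flags on $E$ form a variety $G^\tau/P^\tau$, which is irreducible because $G^\tau$ is connected. Given a flag, let $\p(E)$ and $\n(E)$ be the sheaves of sections of $\ad E$ whose value at $z=0$ lies in $\g_{\ge0}$ and $\g_{>0}$, respectively.

For a scalar $u$, a \emph{$u$-connection} is a flagged bundle with a connection whose only pole is a logarithmic one at $x_1$, with residue in $u\xi+\g_{>0}$. Its deformations are controlled by the self-dual complex
\[
\p(E)\longrightarrow\n(E)\otimes\Omega(x_1),
\]
where $x_1$ denotes the divisor $z=0$. We call the connection \emph{acyclic} if this complex has no hypercohomology. At such a point, the stack of all $u$-connections with varying $u$ is \'etale over the $u$-line.

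Given a framing, let $SE$ be the bundle obtained from $E$ by regluing with $\xi(z)$, so that near $x_1$
\begin{equation}\label{mod}
\ad SE=\bigoplus_n z^{-n}\g_n[[z]].
\end{equation}
It depends only on the grading of $\ad E$ over the formal disc. As a modification of $E$, it is determined by the lattice \eqref{mod}.

Suppose that $u$ is not in the prime field. Then $j+nu\ne0$ for all integers $j$ and all non-zero differences $n$ of weights. By the usual recursion, the eigenspaces of the residue of a $u$-connection $\V$ lift uniquely to a horizontal grading over the formal disc. Modifying along it gives a $(u-1)$-connection $S\V$, with the same restriction to the complement of $x_1$. Only finitely many steps of the recursion enter, so $S$ commutes with reduction modulo $p$ and makes sense in algebraic families. The iterate $S^b\V$ is the modification by $\xi(z)^b$ along the same grading.

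\section{The isolated cases}\label{iso}

An element of $G$ is \emph{isolated} if it is semisimple and its centralizer has semisimple Lie algebra.

\begin{prop}\label{finite}
Let $G$ be simple and simply connected, and let $\rho$ be unitary and rigid. If all $g_i$ are isolated, then $\rho$ has finite image.
\end{prop}

\begin{proof}
By Lemma~\ref{uniq} it suffices to find one tuple in the given classes which has product one and generates a finite group. Braid moves allow us to reorder the classes. In type $A$ all isolated elements are central, so there is nothing to prove.

\emph{Spin groups.} The $g_i$ act as involutions in the real orthogonal representation. Let $V$ be an irreducible real summand of it, of dimension $v$, and let $a_i,b_i$ be the dimensions of the eigenspaces of $g_i$ on $V$. Then $g_i-1$ has rank $a_ib_i$ on both $\Lambda^2V$ and the traceless part of ${\rm Sym}^2V$. The first is a summand of $\g_\rho$, so \eqref{scott} gives $\sum a_ib_i=v(v-1)$. The second has no invariants, so $\sum a_ib_i\ge v(v+1)-2$. Hence $v=1$, and $\rho$ is finite.

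\emph{The groups $\Sp_{2n}$, $n\ge3$.} Each $g_i$ is an involution. Let $2b_i$ be the multiplicity of its eigenvalue $-1$. Change the signs of an even number of the $g_i$ so that $b=\sum b_i$ is minimal. Then $b_i+b_j\le n$ for $i\neq j$. Formulas \eqref{dimf} and \eqref{scott} give
\[
\sum b_i(n-b_i)=\tfrac n2(2n+1),\qquad b\ge2n.
\]
Suppose that $b\ge2n+1$, and let $b_1$ be the largest $b_i$. If $b_1\le n/2$, the sum is at least $nb/2$. Then $b=2n+1$ and all non-zero $b_i$ equal $n/2$, which is impossible for $n\ge3$. If $b_1>n/2$, the sum is at least
\[
b_1(n-b_1)+b_1(b-b_1)\ge b_1(3n+1-2b_1)>\tfrac n2(2n+1),
\]
which is again impossible. So $b=2n$. Cut the sequence $1,\dots,n,1,\dots,n$ into consecutive blocks of lengths $b_i$. The diagonal involutions which are $-1$ on the hyperbolic planes indexed by these blocks form the required tuple.

\emph{Exceptional groups.} Isolated classes correspond to vertices of the alcove. The table lists the dimensions $d$ of the non-central ones, with the types of their centralizers, and all solutions of \eqref{dimf}.
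\[
\begin{array}{|c|l|l|}
\hline
G& d\ \text{(centralizer)}&\text{solutions}\\ \hline
G_2& 6\,(A_2),\ 8\,(A_1A_1)&(6,6,8,8)\\ \hline
F_4& 16\,(B_4),\ 28\,(C_3A_1),&(16,16,36,36),\ (16,16,16,28,28),\\
 & 34\,(A_3A_1),\ 36\,(A_2A_2)&(34,34,36)\\ \hline
E_6& 40\,(A_5A_1),\ 54\,(A_2A_2A_2)&\text{none}\\ \hline
E_7& 64\,(D_6A_1),\ 70\,(A_7),\ 90\,(A_5A_2),\ 100\,(A_3A_3A_1)&\text{none}\\ \hline
E_8& 112\,(E_7A_1),\ 128\,(D_8),\ 162\,(E_6A_2),&(112,128,128,128),\\
 & 168\,(A_8),\ 182\,(A_7A_1),\ 188\,(D_5A_3),&(128,168,200),\\
 & 200\,(A_4A_4),\ 202\,(A_5A_2A_1)&(112,182,202)\\ \hline
\end{array}
\]
In $G_2$ and $F_4$ every semisimple element is conjugate to its inverse. The centre of $\Spin_8\subset F_4$ contains three involutions of type $B_4$ with product one. So the first three solutions are realized inside a maximal torus.

For $(34,34,36)$, let the symmetric group $S_3$ act on $\mathbb R^9$ by three copies of the reflection representation and three copies of the sign. Lift it to $\Spin_9\subset F_4$. A lifted transposition squares to the central involution of $\Spin_9$, so its centralizer has type $A_3A_1$. The lift of order three of a $3$-cycle has fixed spaces of dimensions $12$ and $4$ on the summands of $\mathfrak f_4=\mathfrak{so}_9\oplus\CC^{16}$, so it has type $A_2A_2$. This gives a finite tuple.

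In the case $(128,168,200)$ the orders are $2,3,5$, so the image is finite. In the case $(112,128,128,128)$ the image is a quotient of $\ZZ^2\rtimes\{\pm1\}$. Each $g_i$ acts by $-1$ on the Lie algebra $\mathfrak s$ of its closure. Then $\dim H^1(\mathfrak s)=2\dim\mathfrak s$, so $\mathfrak s=0$ by rigidity.

Finally we exclude $(112,182,202)$. Call the elements $a,b,c$. Their orders are $2,4,6$. The centralizer of a power contains the centralizer of the element, so $b^2$ has type $E_7A_1$ and $c^2$ has type $E_6A_2$. The tuple $(a,bab^{-1},b^2,c^2)$ has product one and type $(112,112,112,162)$. It generates a subgroup of index at most two in $\langle a,b\rangle$. So $b$ acts by $-1$ on the Lie algebra of its centralizer, which is therefore commutative. Being reductive in $\g$, this algebra contains no non-zero nilpotent element. It suffices to show that the adjoint bundle of every $E_8$-bundle with these four local types has a non-zero nilpotent section.

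Use the decomposition $\mathfrak e_8=\g_2\oplus\mathfrak f_4\oplus(\CC^7\otimes\CC^{26})$ under $G_2\times F_4$. An involution of $G_2$ has type $E_7A_1$ in $E_8$, and a generator $w$ of the centre of $\SL_3\subset G_2$ has type $E_6A_2$. In the compact group $G_2$, choose an involution $a_3$ which does not fix the line fixed by $w$ in $\CC^7$. Write $(a_3w)^{-1}=a_1a_2$ with involutions $a_1,a_2$. This is possible because the lifts of $-1$ from the Weyl group are involutions.

For the tuple $(a_1,a_2,a_3,w)$, formula \eqref{scott} gives $\dim H^1(\CC^7)=4+4+4+6-14=4$. Hence $H^{0,1}(\mathfrak e_8)$ is, as an $F_4$-module, the sum of a trivial module and two copies of $\CC^{26}$. A general pair of vectors in $\CC^{26}$ is fixed by a subgroup $\SL_3$. Indeed, the first vector is fixed by $\Spin_8$, and the three $8$-dimensional components of the second reduce this successively to $\Spin_7$, $G_2$ and $\SL_3$. So $\ad E_\beta$ has a non-zero nilpotent section for general $\beta$. This is a closed condition on bundles, so by (H) it holds for all of them.
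\end{proof}

\section{Deforming a local monodromy}\label{fam}

In this section $G$ is simple and simply connected, and $\rho$ is unitary and rigid with local monodromies of finite order. We assume that $g_1$ is not isolated.

\begin{lem}\label{wall}
After enlarging $N$, there are $\tau$, $\xi$ and a framed bundle $E$ with $SE=E(\rho)$ such that:
\begin{enumerate}
\item[(a)] If $v\in\g_n$ is non-zero and $z^jv$ is $\mu_N$-invariant with $j\ne0$, then $j(j+n)>0$.
\item[(b)] $E$ is semistable but not stable, in the sense of Ramanathan.
\end{enumerate}
\end{lem}

\begin{proof}
Frame $E(\rho)$ and choose a non-trivial cocharacter $\eta$ of the centre of $C_G(g_1)$. For rational $a\ge0$, let $E_a$ be obtained by regluing with $\eta(z)^{-a}$. It is a bundle on $X$ for a suitable multiple of $N$. Consider an invariant monomial $z^jv$ of $\ad E(\rho)$, with $v$ of $\eta$-weight $n$. Its order in $\ad E_a$ is $j-an$. If $j=0$, then $n=0$.

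Let $a_1>0$ be the least value at which $j-an$ vanishes for a monomial with $n\ne0$. For $a<a_1$, the order $j-an$ has the sign of $j$. At $a_1$ the sheaf of invariant sections of $\ad E_a$ becomes strictly larger, since monomials come in pairs $\pm(j,n)$. As $\chi(\ad E(\rho))=0$, we get $H^0(\ad E_{a_1})\ne0$. So $E_{a_1}$ is not stable.

Let $\mathfrak q$ be a proper parabolic subalgebra of the generic fibre of $\ad E(\rho)$. Its degree in $\ad E_a$ is
\[
\deg_a\mathfrak q=\deg_0\mathfrak q+\tfrac1N\min_n(v_n-an).
\]
Here $v_n$ is the order of the weight $n$ component of the Pl\"ucker vector of $\mathfrak q$, normalized by $\min v_n=0$. On $[0,a_1]$ only finitely many functions occur as the second term, and $\deg_0\mathfrak q\in\frac1N\ZZ_{<0}$. Hence $\max_{\mathfrak q}\deg_a\mathfrak q$ is a continuous, piecewise linear function with rational coefficients. It is negative at $0$ and non-negative at $a_1$. Let $a_0$ be its first zero. Put $E=E_{a_0}$, and let $\xi$ be $a_0\eta$, rescaled to the new coordinate $z$.
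\end{proof}

By (a), the sheaves $\p(E)$ and $\ad E(\rho)$ have the same invariant sections. So do $\n(E)\otimes\Omega(x_1)$ and $\ad E(\rho)\otimes\Omega$. Rigidity gives
\begin{equation}\label{van}
H^*(\p(E))=0,\qquad H^*(\n(E)\otimes\Omega(x_1))=0.
\end{equation}
Also by (a), the Lie algebra of $C_G(g_1)$ is $\g_0^\tau$.

\begin{lem}\label{levi}
There are a proper standard Levi subgroup $L$, a unitary rigid $\rho_1:\pi\to L$, and an element $\beta$ of $\Lambda=H^{0,1}(\g_{\rho_1})$ such that $E\cong E_\beta$ and $[\h,\beta]=\Lambda$. Here $\h$ is the Lie algebra of $H=C_G(\rho_1)^0$.
\end{lem}

\begin{proof}
Choose a minimal parabolic subgroup to which $E$ has a reduction on which all characters have degree zero. It is proper by (b), and the induced bundle for its Levi subgroup $L$ is stable. By (R), this bundle is $E(\rho_1)$ with $\rho_1$ unitary and irreducible in $L$. The holomorphic structure of $E$ is $\bar\partial+\beta$, with $\beta$ valued in the nilradical. Gauge transformations along the central series make $\beta$ harmonic, so $E\cong E_\beta$.

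The group $H$ acts on $\Lambda\times G^\tau/P^\tau$. An element of $\h$ fixing $\beta$ and the flag of $E$ is a section of $\p(E)$, hence zero. Moreover
\[
0=\chi(\p(E))=\dim\h-\dim\Lambda-\dim G^\tau/P^\tau .
\]
So the orbit of this point is open, and $[\h,\beta]=\Lambda$.

The torus $T_H=Z(L)^0$ is maximal in the reductive group $H$, since $\rho_1$ is irreducible in $L$. A vector fixed by a maximal torus has a closed orbit. As $\Lambda$ has a dense orbit, its only closed orbit is $\{0\}$. Thus $H^{0,1}(\mathfrak l_{\rho_1})=\Lambda^{T_H}=0$. By Hodge symmetry, $\rho_1$ is rigid.
\end{proof}

The open orbit in $\Lambda$ is stable under scalars. After conjugating $\beta$ by $H$, we therefore find a cocharacter $\lambda$ of $T_H$ for which $\beta$ has some weight $e>0$. Write $\g=\bigoplus\g(n)$ for the grading by $\lambda$. For $n\ge1$, let $\U_n$ be the unipotent group with Lie algebra $\bigoplus_{j\ge n}\g(j)$. The connection $\nabla_0=d+\beta$ on $E$ has monodromy
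\[
\rho_0:\pi\to L\ltimes\U_e .
\]
This lifts $\rho_1$, and its class modulo $\U_{e+1}$ is $\beta$, up to sign.

By \eqref{van}, the flagged bundle $E$ carries exactly one $t$-connection $\nabla_t$ for every $t\in\CC$. It is acyclic and depends affinely on $t$. Let $\rho_{(t)}$ be its monodromy. By (a), the connection $D(\rho)$ is a $1$-connection on $E$. Thus $\rho_{(0)}=\rho_0$ and $\rho_{(1)}=\rho$, up to conjugacy.

\begin{lem}\label{period}
There are a positive multiple $m$ of $N$ and an algebraic morphism
\[
\Phi:\GG_m\to\operatorname{Hom}(\pi,G)/\!/G\qquad\text{with}\qquad\Phi(e^{2\pi it/m})=[\rho_{(t)}].
\]
\end{lem}

\begin{proof}
For $t$ outside a countable set, $\rho_{(t)}$ is irreducible. For irrational $t$ its local monodromy at $x_1$ is conjugate to $\rho_0(\gamma_1)\,\xi(e^{-2\pi it/N})$, with the first factor written in the framing. This has centralizer algebra $\g_0^\tau$ and depends only on $t$ modulo $N$. So, for $t$ outside a countable set, the systems $\rho_{(t+jN)}$, $j\in\ZZ$, are rigid and have the same local monodromies. Two of them are therefore conjugate.

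By countability and the identity theorem, $t\mapsto[\rho_{(t)}]$ has a period $m\in N\ZZ_{>0}$. For an invariant regular function $f$, the entire function $f(\rho_{(t)})$ has exponential type, since $\nabla_t$ is affine in $t$. Being periodic, it is a Laurent polynomial in $e^{2\pi it/m}$.
\end{proof}

Now fix $\sigma\in\Aut(\CC)$, and define $0\le c<m$ by $\sigma(\zeta)=\zeta^c$ for $\zeta\in\mu_m$.

\begin{prop}\label{conjfam}
There are irreducible pointed curves $(C,o)$ and $(C',o')$, \'etale over the $u$-line with $u(o)=u(o')=0$, and families $\V$ on $C$ and $\V'$ on $C'$ of $u$-connections, with the following properties. The fibre $\V_o$ is $D(\rho_0^\sigma)$, with a flag for which it is acyclic. The fibre $\V'_{o'}$ is $D(\rho^\sigma)$. For almost all $s$, and for geometric points $y,\tilde y$ of $C_s$ and $y'$ of $C'_s$ with $u(y)$ transcendental over $k$,
\begin{align}
S^m\V_y&\cong\V_{\tilde y}&&\text{if }u(\tilde y)=u(y)-m,\label{r1}\\
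S^c\V_y&\cong\V'_{y'}&&\text{if }u(y')=u(y)-c.\label{r2}
\end{align}
\end{prop}

\begin{proof}
The family $\nabla_u$ on $E$ deforms $D(\rho_0)$. By (a), $\nabla_{1+u}$ is a $u$-connection on $E(\rho)$, and it deforms $D(\rho)$. Both families are acyclic. Their characters are $\Phi(qe^{2\pi iu/m})$, with $q=1$ and $q=e^{2\pi i/m}$ respectively.

Over Artinian $\CC$-algebras, the Riemann--Hilbert correspondence identifies deformations of these flagged connections with deformations $\tilde\rho$ of the flagged monodromy satisfying
\[
\log\tilde\rho(\gamma_1)^N\in-\kappa\xi+\g_{>0},\qquad \tilde\rho(\gamma_i)^N=1\quad(i\ne1),
\]
where $\kappa=2\pi iu$. These conditions are preserved when $\sigma$ acts on coefficients and fixes the variable $\kappa$. Hence $D(\rho_0^\sigma)$ and $D(\rho^\sigma)$, with the conjugate flags, are acyclic. Their unique formal deformations have the characters $\Phi^\sigma(\sigma(q)e^{\kappa/m})$, where $\Phi^\sigma=\sigma\Phi\sigma^{-1}$.

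Let $C$ and $C'$ be \'etale charts at these two points of the stack of $u$-connections. By the identity theorem, the characters of $\V$ and $\V'$ are
\[
\Phi^\sigma(e^{2\pi iu/m})\qquad\text{and}\qquad\Phi^\sigma(e^{2\pi i(u+c)/m})
\]
on all of $C$ and $C'$. Outside finitely many points, $\Phi^\sigma$ takes values in the irreducible locus, since it passes through $[\rho^\sigma]$. There the character determines the representation. So, for very general complex $y$, the two sides of \eqref{r1} or \eqref{r2} have conjugate monodromy. They also have conjugate residues, whose eigenvalues do not differ by non-zero integers. They are therefore isomorphic.

Being isomorphic is a constructible condition on $(y,\tilde y)$ or $(y,y')$. After spreading out, it holds wherever $u(y)$ is not a root of a fixed monic polynomial over $R$.
\end{proof}

\section{The main result}\label{main}

We first prove Theorem~\ref{thm2}(i), in the following form.

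\begin{thm}\label{frob}
Let $G$ be connected reductive, and let $\rho$ be unitary and rigid, with local monodromies of finite order. There is an $M$ such that, for every $\sigma\in\Aut(\CC)$ and almost all admissible $s$,
\[
F^*E(\rho)_s\cong D(\rho^\sigma)_s
\]
as $G$-connections.
\end{thm}

The proof is by induction on $\dim G$ and occupies the next four subsections.

\subsection{First reductions}\label{red}
Since $\pi$ is free, $\rho$ lifts to the product of $Z(G)^0$ and the simply connected cover of $G^{\rm der}$. The lift is unitary and rigid, with local monodromies of finite order. For a torus the theorem holds with $M=N$, because then $\rho^\sigma=\rho^p$. So we may assume that $G$ is simple and simply connected.

Suppose that $\rho$ is finite. We may assume that it is defined over a Galois number field. Let $\sigma_s$ be the Frobenius element of this field determined by $s$. Trivializing $\rho$ on a finite cover, we see that $F^*E(\rho)_s=D(\rho^{\sigma_s})_s$. Take $M=N$. Then $\rho^{\sigma_s}$ and $\rho^\sigma$ are finite and rigid with the same local classes, so they are conjugate by Lemma~\ref{uniq}.

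By Proposition~\ref{finite} we may now assume that $g_1$ is not isolated, and we use the notation of Section~\ref{fam}. Let $M$ be a common multiple of $2N$, of $m$, and of the integer which the induction gives for $\rho_1$. Fix $\sigma$ and an admissible $s$, enlarging $R$ as needed. We have an isomorphism of $L$-connections
\begin{equation}\label{ind}
F^*E(\rho_1)_s\cong D(\rho_1^\sigma)_s=:\mathcal D_1 .
\end{equation}

\subsection{Comparison of two Lagrangian subspaces}
Let $H'$ be the identity component of the automorphism group of the $G$-connection induced by $\mathcal D_1$, and let $\h'$ be its Lie algebra. It contains the reduction of $H^\sigma$ and the Frobenius twist of $H_s$. It equals both, since $\dim\h'=\dim H$. Both identifications are the identity on the split torus $T_H=Z(L)^0$, because \eqref{ind} is an isomorphism of $L$-connections.

Put $\HH=H^1(\g_{\rho_1})$, and let $\HH'$ be the first de Rham cohomology of $\mathcal D_1$ with coefficients in $\g$. These are symplectic spaces. The space $\HH'$ has two $H'$-stable Lagrangian subspaces. The first is $\Lambda'=F^*\Lambda_s$, where $\Lambda$ is viewed as coherent cohomology and $F^*$ is as in \eqref{conj}. The second, $\Lambda''$, is the reduction of $\sigma(\Lambda)\subset H^1(\g_{\rho_1^\sigma})$.

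\begin{lem}\label{lag}
$\Lambda'=\Lambda''$.
\end{lem}

\begin{proof}
Consider the quadratic cone $\{b\in\HH:[b,b]=0\}$ of Goldman and Millson \cite{GM}. The bracket takes values in $H^2(\g_{\rho_1})=\h^*$, and it is the moment map for $H$, up to a constant. The cone contains $\Lambda$, and its tangent space at $\beta$ is $[\h,\beta]^\perp=\Lambda$. So $\Lambda$ is an irreducible component of the cone. It is therefore stable under the identity component of the centralizer of $H$ in $\Sp(\HH)$.

Fix an ordering of the weights of $T_H$ and decompose
\[
\g_{\rho_1}=\bigoplus_\varpi V_\varpi\otimes W_\varpi .
\]
Here $V_\varpi$ is the irreducible $H$-module of highest weight $\varpi$, and $W_\varpi$ is the local system of highest weight vectors. Then $\Lambda=\bigoplus V_\varpi\otimes H^{0,1}(W_\varpi)$. The centralizer acts on $H^1(W_\varpi)$ as the general linear, symplectic or orthogonal group, according as $V_\varpi$ is not self-dual, orthogonal or symplectic. Hence one of the following holds for each $\varpi$:
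\begin{enumerate}
\item $H^{0,1}(W_\varpi)$ is $0$ or all of $H^1(W_\varpi)$;
\item $V_\varpi$ and $W_\varpi$ are symplectic, $\dim H^1(W_\varpi)=2$, and $H^{0,1}(W_\varpi)$ is an isotropic line.
\end{enumerate}

The decomposition is compatible with $\sigma$, with $F^*$ and, for large $p$, with reduction. So \eqref{ind} identifies $F^*E(W_\varpi)_s$ with $D(W_\varpi^\sigma)_s$. It remains to compare the highest weight spaces $\Lambda'_\varpi$ and $\Lambda''_\varpi$. Both have the dimension of $H^{0,1}(W_\varpi)$, so they agree in case (1).

In case (2), each is one of the two isotropic lines. We have $H^0(W_\varpi)=0$, since $\h$ has no symplectic constituent. The invariant $\delta$ of the Appendix distinguishes the two lines over $\CC$ by Lemma~\ref{parity}, and hence for almost all $s$. By Proposition~\ref{sign}, it takes the same value on $\Lambda'_\varpi$ and $\Lambda''_\varpi$.
\end{proof}

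\subsection{Frobenius at the wall}

\begin{lem}\label{start}
The flagged connections $F^*E_s$ and $(\V_o)_s$ are isomorphic.
\end{lem}

\begin{proof}
We first ignore the flags. Put $\A=F^*E_s$ and $\B=D(\rho_0^\sigma)_s$. Both are induced from torsors with connection under the twist of $\U_e$ by $\mathcal D_1$. Their classes modulo $\U_{e+1}$ lie in the $\lambda$-weight space $\Lambda'(e)$, by Lemma~\ref{lag}. By Lemma~\ref{levi}, each of these two classes $b$ satisfies $[\h',b]=\Lambda'$. So both lie in the open orbit of the centralizer of $\lambda$ in $H'$ on $\Lambda'(e)$. This centralizer acts on the torsors without changing the induced $G$-connections. We may thus assume that $\A$ and $\B$ have the same class $b_0$ modulo $\U_{e+1}$.

Suppose that they agree modulo $\U_{n+e}$ for some $n\ge1$. Then $\B$ is obtained from $\A$ by twisting with a torsor under the $\A$-twist of $\U_{n+e}$. Let $b\in\HH'(n+e)$ be the leading class of this torsor. The group $\U_{n+e}/\U_{n+2e+1}$ is commutative, so $b$ lifts to the de Rham cohomology of its $\A$-twist. The obstruction to such a lift is $[b_0,b]\in H^2_{\dR}$, which must therefore vanish. This means that
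\[
b\in[\h',b_0]^\perp=\Lambda'.
\]
Hence $b=[h,b_0]$ for some $h\in\h'(n)$. Acting on $\B$ by $\exp(\pm h)\in H'$, we make $\A$ and $\B$ agree modulo $\U_{n+e+1}$. After finitely many steps we obtain $\A\cong\B$.

Since $(\V_o)_s$ is acyclic, it is an open point in the stack of $0$-connections. So a dense open set of flags on $\A$ gives a flagged connection isomorphic to $(\V_o)_s$. Likewise, by \eqref{van}, a dense open set of flags on $E_s$ gives the original flagged bundle. Frobenius is a homeomorphism between the two irreducible varieties of flags, so the two open sets meet.
\end{proof}

\subsection{The shift by $p$}
Let $y$ and $y'$ be the $k[[\epsilon]]$-points of $C_s$ and $C'_s$ which pass through $o$ and $o'$ and have $u=\epsilon$. Since $s$ is admissible, $p=jm+c$ with $j\ge0$. Work over an algebraic closure of $k((\epsilon))$. Applying \eqref{r1} $j$ times gives $S^{jm}\V_y\cong\V_{\tilde y}$ for a point $\tilde y$ with
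\[
u(\tilde y)=\epsilon-jm=\epsilon+c .
\]
Then \eqref{r2} gives
\begin{equation}\label{shift}
S^p\V_y\cong\V'_{y'} .
\end{equation}
The right side has a model over $k[[\epsilon]]$ with the stable special fibre $D(\rho^\sigma)_s$. We construct a model of the left side with special fibre $F^*E(\rho)_s$.

Over $k[[z,\epsilon]]$, let $\theta$ be the action of $z\partial_z$ on $\ad\V_y$. The $p$-curvature $\theta^p-\theta$ is a horizontal, $\mu_N$-invariant derivation, so it is given by a section $\psi$ of $\ad\V_y$. By Lemma~\ref{start}, $\psi$ is divisible by $\epsilon$. The residue of $\V_y$ is also divisible by $\epsilon$, and it has the form $\epsilon\varrho$ with $\varrho\in\xi+\g_{>0}$. Put $\psi'=-\psi/\epsilon$. Then $\psi'\equiv\varrho$ modulo $(z,\epsilon)$.

Modulo $(z,\epsilon)$, the eigenvalues of $\ad\psi'$ are thus the weights $n$ of $\xi$. The operators
\begin{equation}\label{proj}
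\lim_{l\to\infty}\bigl(1-(\ad\psi'-n)^{p-1}\bigr)^{p^l}
\end{equation}
are the projectors of a horizontal grading of the Lie algebra $\ad\V_y$ over $k[[z,\epsilon]]$. At $z=0$ this is the eigenspace decomposition of the residue. So, after inverting $\epsilon$, it is the grading used to define $S$. Modifying along it by $\xi(z)^p$ gives a model of $S^p\V_y$ over $k[[\epsilon]]$.

At $\epsilon=0$ we have $\psi'=F^*\varphi$, by Lemma~\ref{start} and Cartier's theorem. Here $\varphi$ is an invariant section of $\ad E_s$ over the formal disc, with $\varphi(0)\in\xi+\g_{>0}$. Let $\bigoplus\mathfrak a_n$ be the grading of $\ad E_s$ defined by $\varphi$ through \eqref{proj}. The special fibre of our model is $F^*E'$, where $E'$ is the modification of $E_s$ with adjoint lattice $\bigoplus z^{-n}\mathfrak a_n$.

We claim that $E'=E(\rho)_s$. Let $\mathcal L=\bigoplus z^{-n}\g_n[[z]]$ be the adjoint lattice of $E(\rho)_s=SE_s$. It is a Lie algebra, and it contains $\varphi$ by Lemma~\ref{wall}(a). So the projectors onto the $\mathfrak a_n$ preserve $\mathcal L$. By Nakayama's lemma, the $n$-th projector maps $\g_n[[z]]$ onto $\mathfrak a_n$. Hence $z^{-n}\mathfrak a_n\subset\mathcal L$ for all $n$. The two lattices have the same determinant, so they are equal. This proves the claim.

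The bundle $\ad E(\rho)_s$ is semistable, so its Frobenius pullback is semistable as a connection. Lemma~\ref{sep}, applied to \eqref{shift}, gives $F^*E(\rho)_s\cong D(\rho^\sigma)_s$. This completes the proof of Theorem~\ref{frob}.\qed

\subsection{Proof of Theorem~\ref{thm2}}
Part (i) is Theorem~\ref{frob}. Suppose that $\rho$ is unitary and that $\sigma$ fixes $\mu_M$. Applying (i) to $\sigma$ and to the identity gives $D(\rho^\sigma)_s\cong D(\rho)_s$ for almost all $s$ with $p\equiv1\pmod M$. So $\rho^\sigma$ is conjugate to $\rho$, which proves the assertion on traces.

For (ii), lift $\rho$ as in Section~\ref{red}. This affects neither the vanishing of the $p$-curvature nor the unitarity of any conjugate, so we may take $G$ simply connected. Up to conjugacy there are finitely many unitary rigid $\rho'$ with $\rho'(\gamma_i)^N=1$ for all $i$. Choose $M$ so that Theorem~\ref{frob} holds for all of them. If $\rho^{\sigma^{-1}}$ is unitary, then $D(\rho)_s$ is a Frobenius pullback, and its $p$-curvature vanishes.

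Conversely, suppose that $D(\rho)_s=F^*E'$. Since $D(\rho)_s$ is stable, so is $E'$. By \eqref{conj} and rigidity, $H^1(\ad E')=0$. We may assume that $R$ is smooth over $\ZZ$. Lift $s$ to an injective homomorphism from $R$ to the Witt ring $W(k)$, and identify an algebraic closure of its fraction field with $\CC$ over $R$. As $X$ is a curve, $E'$ lifts to $W(k)$. The generic fibre of the lift is stable, and its adjoint bundle has vanishing $H^1$. By (R), it is $E(\rho')$ for one of our finitely many $\rho'$. Lemma~\ref{sep} gives $E'\cong E(\rho')_s$. Hence, by Theorem~\ref{frob},
\[
D(\rho)_s\cong F^*E(\rho')_s\cong D(\rho'^\sigma)_s .
\]
For almost all $s$ this forces $\rho$ to be conjugate to $\rho'^\sigma$. So $\rho^{\sigma^{-1}}$ is unitary.\qed

\subsection{Proof of Theorem~\ref{thm1}}
By \cite[Thm.~13.0]{Ka70}, a connection whose $p$-curvature vanishes for almost all $p$ has regular singularities and local monodromies of finite order. So $\nabla$ is the restriction of $D(\rho)$, where $\rho$ is its monodromy. For any $\sigma$ there are admissible $s$ at which the $p$-curvature vanishes and Theorem~\ref{thm2}(ii) applies. Hence every conjugate of $\rho$ under $\Aut(\CC)$ is unitary.

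By \cite[Thm.~1.2]{KP}, an irreducible, cohomologically rigid $G$-local system with quasi-unipotent local monodromies and finite abelianization is conjugate into $G(\mathcal O_K)$ for a number field $K$. This applies to $\rho$, whose abelianization is generated by elements of finite order. A subgroup of $G(\mathcal O_K)$ which is bounded under every complex embedding of $K$ is finite.\qed

\appendix
\section{Lagrangian subspaces and Frobenius}

Let $W$ be a symplectic local system on $X$ with $H^0(W)=0$. The cup product is a non-degenerate quadratic form on $H^1(W)$. For a connection $\V$ on a vector bundle and a subspace $\Lambda\subset H^1_{\dR}(\V)$, in any characteristic, put
\[
\delta(\V,\Lambda)=\dim\{\omega\in H^0(\V\otimes\Omega):[\omega]\in\Lambda\}\pmod 2 .
\]
We adapt Mumford's argument for theta characteristics \cite{Mu}.

\begin{lem}\label{parity}
For $\V=D(W)$ and Lagrangian $\Lambda$, the number $\delta(\V,\Lambda)$ is locally constant in the pair $(W,\Lambda)$. For two Lagrangian subspaces,
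\[
\delta(\V,\Lambda)-\delta(\V,\Lambda')\equiv\dim\Lambda/(\Lambda\cap\Lambda')\pmod2 .
\]
\end{lem}

\begin{proof}
Choose an ordinary point $x$ of $X$, with coordinate $z$, and a large integer $n$. Let $Q$ be the space of formal sections of $\V$ at $x$ with a pole of order at most $n$, modulo horizontal sections and sections divisible by $z^{n+1}$. The form $\operatorname{Res}\langle f,\nabla g\rangle$ on $Q$ is symmetric and non-degenerate. The regular sections form a Lagrangian subspace $Q_0$, of dimension $n\dim W$.

Consider the global $\V$-valued forms whose only pole is at $x$, of order at most $n+1$ and with zero residue. Local integration embeds this space in $Q$. It also maps onto $H^1(W)$, with kernel $\nabla H^0(\V(nx))$, and the form on $Q$ induces the cup product. The preimage $\tilde\Lambda$ of $\Lambda$ is therefore isotropic. Since $\dim H^1(W)=-2\chi(\V)$, it has dimension $n\dim W$, so it is Lagrangian in $Q$. It varies continuously with $(W,\Lambda)$, and $\delta(\V,\Lambda)\equiv\dim(\tilde\Lambda\cap Q_0)$.

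Two Lagrangian subspaces of a quadratic space lie in the same connected family if and only if their intersection has even codimension in each. Both assertions follow.
\end{proof}

\begin{prop}\label{sign}
Let $W$ be unitary as well, and let $2N$ divide $M$. For every $\sigma$ and almost all admissible $s$,
\begin{equation}\label{eqsign}
\delta\bigl(F^*E(W)_s,\ F^*H^1(E(W)_s)\bigr)=\delta\bigl(D(W^\sigma),\ \sigma H^{0,1}(W)\bigr).
\end{equation}
\end{prop}

\begin{proof}
Both sides are additive in $W$. We show that both depend only on the local monodromy classes, and then reduce to an explicit case.

\emph{The left side.} Let $B\subset F_*\Omega$ be the bundle of locally exact forms. It carries a non-degenerate alternating pairing with values in $\Omega$ \cite[\S4]{Ray}. By \eqref{conj}, a form has its class in $F^*H^1$ exactly when the Cartier operator kills it. So the left side is $h^0(E(W)_s\otimes B)$ modulo $2$. The invariant sections of $E(W)_s\otimes B$ form a bundle on $\PP^1$ with a non-degenerate quadratic form valued in the canonical bundle. By Mumford's theorem \cite{Mu}, the parity of $h^0$ is constant in connected families of such bundles. By (H), two symplectic bundles with the same local types lie in a connected family, and this family stays connected for almost all $s$.

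\emph{The right side.} Let $\mathcal R$ be the variety of symplectic representations with the given local classes and with $H^0=0$. We claim that all its unitary points lie in one connected component. Consider the dense open part of the stack in (H) where $H^0(E)=0$ and $h^0(\ad E)$ is minimal. For a unitary point of $\mathcal R$, this part contains $E_\beta$ for general small $\beta$, and $E_\beta$ carries the connection $d+\beta$. So the obstruction to the existence of a connection vanishes identically there, and the connections form an affine bundle over it. This is a connected family, and the path $d+a\beta$, $0\le a\le1$, joins the given unitary point to it within $\mathcal R$. The claim follows.

For unitary $W$ we have $\delta(D(W),H^{0,1}(W))=0$. By Lemma~\ref{parity}, the pairs $(W,\Lambda)$ with $\delta=0$ over our component of $\mathcal R$ form a connected component of the algebraic variety of all pairs with $\Lambda$ Lagrangian. The automorphism $\sigma$ carries it to a connected component of the conjugate variety. There $\delta$ is again constant.

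\emph{Hyperbolic systems.} Let $W=A\oplus A^\vee$, with $A$ a non-trivial character of order dividing $M$. Put $E=E(A)$ and $D=D(A^\sigma)$, so that $D_s=F^*E_s$. By Serre duality, the left side of \eqref{eqsign} is
\[
h^0(E_s\otimes B)+h^1(E_s\otimes B)\equiv\chi(E_s\otimes B)=\chi(D)-\chi(E).
\]
For the Lagrangian subspace $\Lambda_0=H^1((A^\sigma)^\vee)$ we find
\[
\delta\equiv h^0(D)+h^0(D^\vee\otimes\Omega)\equiv\chi(D).
\]
The subspace $\sigma H^{0,1}(W)$ meets $\Lambda_0$ in codimension $\dim H^{0,1}(A)=-\chi(E)$. By Lemma~\ref{parity}, the right side of \eqref{eqsign} is also $\chi(D)-\chi(E)$ modulo $2$.

\emph{The general case.} Let the eigenvalues of $W$ at $x_i$ be $a_{ij}^{\pm1}$, for $1\le j\le n$. Choose $b_j\in\mu_{2N}\setminus\{1\}$ with $b_j^2=\prod_ia_{ij}$. Add four points to $X$, and define non-trivial characters by their local monodromies at the old and the new points:
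\begin{align*}
A_j&=(1,\dots,1;\ b_j,b_j^{-1},-1,-1),\\
A'_j&=(a_{1j},\dots,a_{rj};\ b_j^{-1},b_j^{-1},1,1),\\
A''&=(1,\dots,1;\ 1,1,-1,-1).
\end{align*}
Write $h(A)=A\oplus A^\vee$. The systems $W\oplus\bigoplus_jh(A_j)$ and $\bigoplus_j\bigl(h(A'_j)\oplus h(A'')\bigr)$ have the same local classes. Since \eqref{eqsign} holds for all the hyperbolic summands, it holds for $W$.
\end{proof}

\end{document}
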